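# Mean-field limit and global regularity for Kraichnan's randomly coupled Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Kraichnan's random coupling model of turbulence, in which $N$ incompressible flows advect one another through a frozen random tensor. We treat viscous, statistically homogeneous flows in any dimension, with data of arbitrary size. As $N\to\infty$, all Leray–Hopf solutions converge, uniformly in time, to a self-consistent Gaussian process whose covariance solves the equations of the direct interaction approximation. These equations are shown to have a unique global solution, with nonnegative spectrum, for all data of finite energy. For regular data, the finite system has a global strong solution with probability tending to one. The proof averages over the couplings and represents the resulting Gaussian field on a Hilbert space of trees, where the energy is a subcritical quantity.

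**Contents.** 1 Introduction · 2 Mathematical setting · 3 Gaussian averaging and mean-field limits · 4 Response function and dissipation range · 5 Discussion · A Proofs

## 1 Introduction

The moments of a turbulent velocity field obey an infinite hierarchy of equations. Truncating the hierarchy can produce functions that are the moments of no random field: the quasi-normal closure, for instance, develops negative energy spectra [21]. In 1959 Kraichnan proposed the *direct interaction approximation* (DIA), a closed system for the two-time covariance and the mean response [16]. It became the prototype of later two-point closures and of mode-coupling theory.

Kraichnan's main argument for its consistency is that it should be exact for a model. One takes $N$ copies of the fluid, couples them through random coefficients that conserve energy, and lets $N\to\infty$ [17, 14]. The limit should be a Gaussian process solving a generalized Langevin equation [18, 19]. Related large-$N$ models were studied in [20, 10], and a Markovian variant in [12].

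These derivations are formal. To our knowledge, the limit has not been proved for the Navier–Stokes equations, and the three-dimensional DIA equations were not known to have global solutions. The closest rigorous results concern finitely many unknowns per site, with noise. Ben Arous, Dembo and Guionnet [4] derived the mode-coupling equations of spherical spin glasses, which were further analyzed in [13, 9] and extended to two coupled systems in [1]. A Markovian closure of the Burgers equation was studied in [2]. The fluid problem has an additional difficulty: for every $N$, the model contains the Navier–Stokes equations as a subsystem, so only weak solutions are available a priori.

The purpose of this paper is to prove Kraichnan's assertion. We start from the idea that Cabana and Touboul [7], following Ben Arous and Guionnet [5], applied to random neural networks. Gaussian couplings can be integrated out exactly. What remains is a Gaussian field whose covariance depends only on the empirical correlations, and this leads to a Gaussian limit with closed moment equations.

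Our setting differs in three ways. There is no Brownian noise, so we average by successive conditioning rather than through Girsanov's formula. The couplings are symmetric, which produces a memory term. Finally, the nonlinearity is quadratic and loses a derivative. We handle the last two points by defining the effective field on the same Hilbert space in which the limit process takes its values.

Section 2 presents the model and the results, and Section 3 proves the mean-field limit. Section 4 treats the response function and the decay of the spectrum. Technical lemmas are proved in Appendix A.

## 2 Mathematical setting

### 2.1 The random coupling model

Fix $d\ge2$ and $\nu>0$. All fields on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ are real, divergence free and of zero mean. The model, in the form of [14], is
$$\partial_tu^\alpha+\frac1N\sum_{\beta,\gamma=1}^N\varphi_{\alpha\beta\gamma}\,(u^\beta\cdot\nabla)u^\gamma+\nabla\pi^\alpha=\nu\Delta u^\alpha+f^\alpha,\qquad \alpha=1,\dots,N.\tag{1}$$

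The tensor $\varphi$ is symmetric, and its entries are independent up to this symmetry. They are centered, with $\mathbb Ee^{\lambda\varphi_{\alpha\beta\gamma}}\le e^{\kappa\lambda^2/2}$ for a fixed $\kappa$. The law of an entry depends only on how many of its indices coincide, and its variance is $1$ when the indices are distinct. Gaussian entries and random signs are both allowed.

The pairs $(u_0^\alpha,f^\alpha)$ are independent copies of a pair $(u_0,f)$ and are independent of $\varphi$. The fields $u_0$ and $f$ are independent, centered and Gaussian, with translation invariant laws. Their spectra are
$$C_0(k)=\mathbb E\,\hat u_0(k)\hat u_0(k)^*,\qquad W(k;t,s)=\mathbb E\,\hat f(k,t)\hat f(k,s)^*.$$
For an integer $\sigma\ge0$, we consider the assumption
$$\int_\Gamma|k|^{2\sigma}\Big(\operatorname{tr}C_0(k)+\int_0^\infty\operatorname{tr}W(k;t,t)\,dt\Big)dk<\infty.\tag{$H_\sigma$}$$
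Here $\Gamma=\mathbb Z^d$ and $dk$ is counting measure. For the limit equations we also allow $\Gamma=\mathbb R^d$, in which case $u_0$ and $f$ are homogeneous fields on $\mathbb R^d$ with spectral densities $C_0$ and $W$.

We equip $\mathbb R^N$ with $\langle a,b\rangle_N=N^{-1}a\cdot b$ and the corresponding norm $|\cdot|_N$. We write $\|u\|_\sigma^2=\sum_k|k|^{2\sigma}|\hat u(k)|_N^2$. Repeated Cartesian indices are summed. Let $P(k)=I-k\otimes k/|k|^2$, with $P(0)=0$, and set
$$M_{ijl}(k)=-\tfrac{\mathbf i}2\big(k_jP_{il}(k)+k_lP_{ij}(k)\big),\qquad \Phi_N(a,b)^\alpha=\frac1N\sum_{\beta,\gamma}\varphi_{\alpha\beta\gamma}a^\beta b^\gamma .$$
Then (1) reads
$$\partial_tu=\nu\Delta u+B_N(u,u)+f,\qquad B_N(u,v)_i=M_{ijl}(-\mathbf i\nabla)\,\Phi_N(u_j,v_l).$$

Since $\varphi$ is symmetric, the form $b(u,v,z)=\int\langle\Phi_N(u_j,\partial_jv_i),z_i\rangle_N\,dx$ is antisymmetric in $(v,z)$. The classical theory [24] therefore applies. There is at least one global *Leray–Hopf solution*, that is, a weakly continuous distributional solution satisfying
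$$\|u(t)\|_0^2+2\nu\int_0^t\|u\|_1^2\le\|u(0)\|_0^2+2\int_0^t\langle f,u\rangle\qquad\text{for all }t.$$
For data in $H^\sigma$ with $\sigma>d/2$, there is a unique local *strong solution*, continuous in $H^\sigma$. It can be continued as long as $\|u\|_\sigma$ stays bounded, and Leray–Hopf solutions agree with it while it exists.

*Remark.* Suppose $\varphi\ne0$, and let $a$ maximize $\varphi(a,a,a)$ on a sphere. Then $\Phi_N(a,a)=\lambda a$ with $\lambda>0$. The fields $u^\alpha=\lambda^{-1}a^\alpha v$ solve (1) with $f=0$ exactly when $v$ solves the Navier–Stokes equations. Regularity for all data is thus at least as hard for (1) as for a single fluid.

### 2.2 Heuristic approach to the mean-field equations

Suppose the flows were independent of $\varphi$. The nonlinear term acting on one flow would then be a Gaussian force $\Xi$, with covariance quadratic in the empirical covariance $C$. Because $\varphi$ is symmetric, this flow also perturbs the others, and the perturbation returns to it through their mean response $R$. One is led to the Langevin equation
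$$(\partial_t+\nu|k|^2)\hat u(k,t)=\int_0^t\Sigma(k;t,r)\hat u(k,r)\,dr+\hat\Xi(k,t)+\hat f(k,t).\tag{2}$$
The memory kernel $\Sigma$ and the spectrum $F$ of $\Xi$ are
$$\begin{aligned}\Sigma_{im}(k;t,r)&=4\int_\Gamma M_{ijl}(k)\,R_{jn}(k-q;t,r)\,M_{nmo}(k-q)\,C_{lo}(q;t,r)\,dq,\\ F_{in}(k;t,r)&=2\int_\Gamma M_{ijl}(k)\,\overline{M_{nmo}(k)}\,C_{jm}(k-q;t,r)\,C_{lo}(q;t,r)\,dq.\end{aligned}\tag{3}$$
Self-consistency gives the **DIA equations**, written here with $k$ omitted:
$$(\partial_t+\nu|k|^2)R(t,s)=\int_s^t\Sigma(t,r)R(r,s)\,dr,\qquad R(s,s)=P,\tag{4}$$
$$C(t,s)=R(t,0)C_0R(s,0)^*+\int_0^t\!\!\int_0^sR(t,r)\,(F+W)(r,r')\,R(s,r')^*\,dr'dr.\tag{5}$$
Differentiating (5) gives the usual evolution equation for $C$. For isotropic data on $\mathbb R^3$, the system reduces to the scalar equations of [16]. The argument above serves only as motivation.

We understand (4) in Duhamel form. A measurable pair $(C,R)$ is called *admissible* if, for every $T$, both of the following are finite:
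$$\|C\|_T=\sup_{s,t\le T}\int_\Gamma|C(k;t,s)|\,dk,\qquad \|R\|_T=\sup_{k,\;s\le t\le T}\big(1+|k|\sqrt{t-s}\big)|R(k;t,s)|.$$

### 2.3 Summary of the results

The first theorem concerns the limit equations.

**Theorem 1.** *Let $\Gamma=\mathbb Z^d$ or $\mathbb R^d$, and assume $(H_0)$. Equations (3)–(5) have a unique admissible solution, defined for all times. The function $C$ is the spectrum of a centered homogeneous Gaussian process solving (2). In particular, $C(k;t,t)\ge0$ for almost every $k$.*

For $\Gamma=\mathbb Z^d$, let $Q$ be the law of this process on $\mathcal X=L^2(\mathbb R_+;H^1(\mathbb T^d))$. Let $\mathcal W_2$ be the quadratic Wasserstein distance between laws on $\mathcal X$. To a solution of (1) we associate
$$\hat\mu_N=\frac1N\sum_\alpha\delta_{u^\alpha},\qquad C_N(k;t,s)=\frac1N\sum_\alpha\hat u^\alpha(k,t)\hat u^\alpha(k,s)^*.$$

**Theorem 2.** *Assume $(H_0)$ and let $\delta>0$. With probability tending to one as $N\to\infty$, every Leray–Hopf solution of (1) satisfies*
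$$\sup_{s,t\ge0}\sum_k|C_N(k;t,s)-C(k;t,s)|\le\delta,\qquad \mathcal W_2(\hat\mu_N,Q)\le\delta.$$

For a strong solution, let $\mathcal U_N(t,s)$ be the complexified solution operator of the linearized equation $\partial_tv=\nu\Delta v+2B_N(u,v)$. Let $R_N(k;t,s)$ be the average over $\alpha$ of the block of $\mathcal U_N(t,s)$ that maps mode $k$ of flow $\alpha$ to itself.

**Theorem 3.** *Assume $(H_\sigma)$ for an integer $\sigma>d/2$.*

1. *With probability tending to one, (1) has a strong solution on $[0,\infty)$. It is bounded in $H^\sigma$ by a constant independent of $N$.*
2. *For each fixed $m$, the law of $(u^1,\dots,u^m)$ converges to $Q^{\otimes m}$.*
3. *For all $k\ne0$ and $t\ge s$, $R_N(k;t,s)\to R(k;t,s)$ in probability.*

In 2 and 3, we set $u=0$ when there is no global strong solution. None of these results requires small data or large viscosity.

## 3 Gaussian averaging and mean-field limits

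Throughout, $A$ denotes a constant that may change from line to line. It never depends on $N$ or on the accuracy parameter $\eta$ introduced below.

### 3.1 Construction of the effective field

Let $\mathcal K$ be the real Gaussian Hilbert space generated by $(u_0,f)$. Translations act on it by a strongly continuous orthogonal group $\Theta_x$. We have $u_0(x)=\Theta_xU_0$ and $f(t,x)=\Theta_xf(t)$, with $U_0\in\mathcal K^d$ and $f\in L^2(\mathbb R_+;\mathcal K^d)$.

For fixed $a,b\in\mathbb R^N$ and Gaussian couplings, a coordinate of $\Phi_N(a,b)$ is a Gaussian variable. To leading order, its covariance is that of a symmetric product:
$$\langle a\vee b,a'\vee b'\rangle=\langle a,a'\rangle\langle b,b'\rangle+\langle a,b'\rangle\langle b,a'\rangle.\tag{6}$$
We build a space that is closed under this product. Set $\mathcal H_0=\mathcal K$ and $\mathcal H_{n+1}=\mathcal K\oplus(\mathcal H_n\vee\mathcal H_n)$, where the symmetric Hilbert tensor square carries the inner product (6). These spaces increase with $n$, and $\mathcal H$ denotes the completion of their union. Then $\vee$ maps $\mathcal H\times\mathcal H$ into $\mathcal K^\perp$, and $|a\vee b|\le\sqrt2|a||b|$. Iterated products of an orthonormal basis of $\mathcal K$ give an orthogonal basis of $\mathcal H$, indexed by binary trees. The construction is a nonlinear analogue of the full Fock space of free probability [26].

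Define $a\lrcorner b$ by $\langle a\lrcorner b,c\rangle=\langle a\vee c,b\rangle$. Thus $a\lrcorner\mathcal K=0$ and $a\lrcorner(b\vee c)=\langle a,b\rangle c+\langle a,c\rangle b$. Set
$$\Phi(a,b)=a\vee b+a\lrcorner b+b\lrcorner a.$$
The form $\mathbf T(a,b,c)=\langle\Phi(a,b),c\rangle$ is symmetric, and $|\Phi(a,b)|\le3\sqrt2|a||b|$.

Extend $\Theta_x$ to $\mathcal H$ by $\Theta_x(a\vee b)=\Theta_xa\vee\Theta_xb$. It preserves $\mathbf T$. On the complexification, write $\Theta_x=e^{\mathbf i\mathbf K\cdot x}$ and $\partial_j=\mathbf i\mathbf K_j$, and set $|V|_\sigma=\big||\mathbf K|^\sigma V\big|$. The spectral measures of $\mathbf K$ have densities with respect to $dk$ on $\Gamma$. Indeed, this holds on $\mathcal K$, and it is preserved by $\vee$, which convolves spectral measures.

The limit dynamics is the following deterministic equation in $\mathcal H^d$:
$$\dot U=-\nu|\mathbf K|^2U+B(U,U)+f,\qquad U(0)=U_0,\qquad B(U,V)_i=M_{ijl}(\mathbf K)\Phi(U_j,V_l).\tag{7}$$

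**Proposition 1.** *Under $(H_0)$, equation (7) has a unique mild solution $U\in C([0,\infty);\mathcal H^d)$, and*
$$\tfrac{d}{dt}|U|^2+2\nu|U|_1^2=2\langle f,U\rangle.\tag{8}$$
*If $\Gamma=\mathbb Z^d$ and $(H_\sigma)$ holds, then $U$ is continuous for $|\cdot|_\sigma$, $|U(t)|_\sigma\to0$ as $t\to\infty$, and $\int_0^\infty|U|_{\sigma+1}^2\,dt<\infty$.*

*Proof.* We have $\|e^{-\nu t|\mathbf K|^2}M(\mathbf K)\|\le A(\nu t)^{-1/2}$, and $\Phi$ is bounded on $\mathcal H$. Picard iteration therefore gives a unique local solution, which can be continued as long as $|U|$ stays bounded. It is real, and $P(\mathbf K)U=U$.

Since $|B(U,U)|_{-1}\le A|U|^2$, the energy identity for the linear heat equation applies. Differentiating the invariance of $\mathbf T$ under $\Theta$ gives
$$\langle B(U,U),U\rangle=\mathbf T(U_j,U_i,\partial_jU_i)=-\tfrac12\mathbf T(\partial_jU_j,U_i,U_i)=0.$$
This proves (8). Hence $|U(t)|\le|U_0|+\int_0^t|f|$, and the solution is global.

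Now let $\Gamma=\mathbb Z^d$. The vector $U$ has no zero mode, so $|U|_j\le|U|_{j+1}$. By (8), $\int_0^\infty|U|_1^2<\infty$. For $\sigma\ge1$, Leibniz's rule gives
$$|B(U,V)|_{\sigma-1}\le A\sum_{j=0}^\sigma|U|_j|V|_{\sigma-j}\le A|U|_\sigma|V|_\sigma,\tag{9}$$
which yields local existence for the norm $|\cdot|_\sigma$. Hölder's inequality gives $|U|_j|U|_{\sigma-j}\le|U||U|_\sigma$, so
$$\tfrac d{dt}|U|_\sigma^2+\nu|U|_{\sigma+1}^2\le A\big(|U|^2|U|_\sigma^2+|f|_\sigma^2\big).$$
Since $|U|^2$ is integrable, Gronwall's lemma gives the global bounds. Finally, $|U|_\sigma^2$ is integrable, and its derivative is bounded above by an integrable function. It therefore tends to zero. $\square$

The dimension plays no role in this proof. The field $\Theta_xU(t)$ has the same norm at every point $x$, so its energy controls its supremum.

### 3.2 Identification of the mean-field equations

Define $C$ by
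$$\langle\Theta_xU_i(t),U_j(s)\rangle=\int_\Gamma C_{ij}(k;t,s)e^{\mathbf ik\cdot x}dk.$$
By the Cauchy–Schwarz inequality for spectral measures, $\|C\|_T<\infty$ for all $T$. The following lemma is proved in Appendix A.1.

**Lemma 1.** *(i) If $\|C\|_T<\infty$ for all $T$, then (4) has a solution $R$ with $\|R\|_T<\infty$ for all $T$. (ii) The system (3)–(5) has at most one admissible solution.*

Let $R$ be given by (i), and set $\Xi_i(t)=M_{ijl}(\mathbf K)\big(U_j(t)\vee U_l(t)\big)$.

**Proposition 2.** *For all $t\ge0$,*
$$U(t)=R(\mathbf K;t,0)U_0+\int_0^tR(\mathbf K;t,r)\big(\Xi(r)+f(r)\big)\,dr.\tag{10}$$

*Proof.* Denote the right-hand side by $Y(t)$. The operators $R(\mathbf K;t,r)M(\mathbf K)$ and $|\mathbf K|^{-1}\Sigma(\mathbf K;t,r)$ have norms at most $A(t-r)^{-1/2}$ on bounded time intervals. So $Y$ is locally bounded. By (4) and Fubini's theorem, it is a mild solution of
$$\dot Y=-\nu|\mathbf K|^2Y+\int_0^t\Sigma(\mathbf K;t,r)Y(r)\,dr+\Xi+f.\tag{11}$$

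Since $M_{ijl}$ is symmetric in $(j,l)$, we have
$$B(U,U)=\Xi+\Lambda(U,U),\qquad \Lambda(U,V)_i=2M_{ijl}(\mathbf K)(U_l\lrcorner V_j).$$
To compute $\Lambda(U,Y)$, we use the following identity. For every bounded Borel function $h$,
$$U_l(t)\lrcorner\Big[h(\mathbf K)\big(U_m(r)\vee U_o(r)\big)\Big]=\Big(\int_\Gamma C_{lo}(q;t,r)h(\mathbf K-q)\,dq\Big)U_m(r)+(m\leftrightarrow o).\tag{12}$$
For $h(k)=e^{\mathbf ik\cdot x}$, this is the formula for $a\lrcorner(b\vee c)$. Both sides are continuous under bounded pointwise convergence of $h$, so the general case follows by a monotone class argument.

Apply (12) with $h=R_{jn}(\cdot\,;t,r)M_{nmo}$. The terms of $Y$ that involve $U_0$ and $f$ lie in the complexification of $\mathcal K$, so $\lrcorner$ annihilates them. Comparing with (3), we obtain
$$\Lambda(U(t),Y(t))=\int_0^t\Sigma(\mathbf K;t,r)U(r)\,dr.$$
Consequently, $D=U-Y$ is a mild solution of
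$$\dot D=-\nu|\mathbf K|^2D+\Lambda(U,D)+\int_0^t\Sigma(\mathbf K;t,r)D(r)\,dr,\qquad D(0)=0.$$
Hence $|D(t)|\le A\int_0^t(t-t')^{-1/2}\sup_{r\le t'}|D(r)|\,dt'$ on bounded intervals. This forces $D=0$. $\square$

*Proof of Theorem 1.* The translates of $U_0$, of $f$ and of $\Xi$ span mutually orthogonal subspaces. By (6), the spectrum of $\Xi$ is the kernel $F$ of (3). Taking spectra in (10) gives (5). So $(C,R)$ is an admissible solution, and it is unique by Lemma 1.

Let $Z$ be an isonormal Gaussian process on $\mathcal H$. The field $Z(\Theta_xU(t))$ is centered, homogeneous and Gaussian, with spectrum $C$. Applying $Z$ to (11), with $Y=U$, gives (2). $\square$

### 3.3 Averaging over the couplings

From now on, except in Section 4.2, $\Gamma=\mathbb Z^d$. We show that $(\mathbb R^N,\Phi_N)$ contains an almost isometric copy of any finite part of $(\mathcal H,\Phi)$.

Let $E_0\subset\mathcal K$ be finite dimensional and invariant under $\Theta$. Define $E_{n+1}=E_0\oplus(E_n\vee E_n)$. These spaces are finite dimensional and $\Theta$-invariant, and $\Phi(E_n,E_n)\subset E_{n+1}$. Fix $n$, and choose an orthonormal basis $e_1,\dots,e_L$ of $E_{n+1}$ as follows. The first $n_0$ vectors form a basis of $E_0$. For $l>n_0$,
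$$e_l=\kappa_l^{-1}\,e_{i_l}\vee e_{j_l},\qquad i_l,j_l<l,\qquad \kappa_l^2=1+\mathbf 1_{i_l=j_l}.$$
Each unordered pair of basis vectors of $E_n$ occurs exactly once. We call $\{i_l,j_l\}$ the *children* of $l$.

The coefficient $T_{ijk}=\mathbf T(e_i,e_j,e_k)$ equals $\kappa_l$ if the multiset $\{i,j,k\}$ is $\{i_l,j_l,l\}$ for some $l$. Otherwise it vanishes.

For $l\le n_0$, let $z_l^\alpha$ be the Gaussian variable $e_l$ evaluated on the data of flow $\alpha$. These variables are independent and standard normal. For $l>n_0$, define $z_l\in\mathbb R^N$ by
$$\kappa_lz_l=\Phi_N(z_{i_l},z_{j_l})-\sum_{k<l}T_{i_lj_lk}\,z_k.\tag{13}$$
By construction, the linear map $\iota:e_l\mapsto z_l$ satisfies
$$\Phi_N(\iota a,\iota b)=\iota\,\Phi(a,b)\qquad\text{for }a,b\in E_n.\tag{14}$$

For a polynomial $p$, set $S_N(p)=N^{-1}\sum_\alpha p(z_1^\alpha,\dots,z_L^\alpha)$. The next lemma is proved in Appendix A.2.

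**Lemma 2.** *(i) There is $K=K(\kappa)$ such that, with probability at least $1-e^{-N}$, $|\Phi_N(a,b)|_N\le K|a|_N|b|_N$ for all $a,b$. (ii) Every moment of $S_N(p)$ has a finite limit, and this limit does not depend on the law of the couplings.*

**Proposition 3.** *For every polynomial $p$, $S_N(p)$ converges in $L^2$ to $\mathbb E\,p(Z_1,\dots,Z_L)$, where the $Z_l$ are independent standard normal variables. In particular, $\langle z_l,z_m\rangle_N\to\delta_{lm}$.*

*Proof.* By Lemma 2(ii), applied to the first two moments, it is enough to treat one coupling law. We take the orthogonally invariant Gaussian tensor, with covariance
$$\mathbb E\,\varphi(a_1,a_2,a_3)\varphi(b_1,b_2,b_3)=\sum_{\tau\in S_3}\prod_i a_i\cdot b_{\tau(i)}.$$
We reveal it one slice at a time. This is a tensor version of Trotter's tridiagonalization [25] and of Bolthausen's conditioning [6].

Let $v_1,\dots,v_{n_0}$ be the Euclidean Gram–Schmidt orthonormalization of $z_1,\dots,z_{n_0}$. For $l>n_0$, set $w_l=\varphi(v_{i_l},v_{j_l},\cdot)\in\mathbb R^N$. Let $v_l$ be the normalized component of $w_l$ orthogonal to $v_1,\dots,v_{l-1}$. Let $\mathcal F_l$ be generated by the data and by $w_{n_0+1},\dots,w_l$.

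Each step observes linear functionals of $\varphi$ that are chosen using earlier observations. Hence, given $\mathcal F_{l-1}$, the tensor $\varphi$ retains its original Gaussian law on the orthogonal complement of
$$\mathcal S_{l-1}=\operatorname{span}\{v_{i_m}\odot v_{j_m}\odot y:\ n_0<m<l,\ y\in\mathbb R^N\},$$
where $\odot$ is the symmetrized tensor product.

We claim that, in probability,
$$N^{-1/2}\varphi(v_{i_l},v_{j_l},v_k)\longrightarrow T_{i_lj_lk}\qquad(n_0<l\le L,\ k\le L).\tag{15}$$
Let $m\le l$ be the first index whose children are contained in the multiset $\{i_l,j_l,k\}$, and let $k'$ be the remaining element. Then $\varphi(v_{i_l},v_{j_l},v_k)=w_m\cdot v_{k'}$. There are three cases.

- If $k'>m$, this is zero, since $w_m\in\operatorname{span}(v_1,\dots,v_m)$.
- If $k'<m$, the tensor $v_{i_m}\odot v_{j_m}\odot v_{k'}$ is $\mathcal F_{m-1}$-measurable. It is orthogonal to $\mathcal S_{m-1}$ by the minimality of $m$. So $w_m\cdot v_{k'}$ is conditionally centered Gaussian, with variance at most $6$.
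- If $k'=m$, note that $v_{i_m}\odot v_{j_m}\odot y$ is orthogonal to $\mathcal S_{m-1}$ whenever $y\perp v_1,\dots,v_{m-1}$. So $w_m\cdot v_m$ is distributed as $\kappa_m$ times the length of a standard Gaussian vector in dimension $N-m+1$.

Children precede their parent, so the third case occurs exactly when $T_{i_lj_lk}\neq0$. This proves (15).

We have $\Phi_N(\sqrt Nv_{i_l},\sqrt Nv_{j_l})=w_l=\sum_{k\le l}(w_l\cdot v_k)v_k$. By (15), the vectors $\sqrt Nv_l$ therefore satisfy (13) up to an error that tends to zero. The law of large numbers gives $|z_l-\sqrt Nv_l|_N\to0$ in probability for $l\le n_0$. Lemma 2(i) and induction extend this to every $l$.

The construction is equivariant under $O(N)$, which preserves the joint law of the data and the couplings. So $(v_1,\dots,v_L)$ is a Haar frame. The empirical law of $(\sqrt Nv_l^\alpha)_l$ then converges weakly, in probability, to the standard Gaussian law, and so does that of $(z_l^\alpha)_l$. The moment bounds of Lemma 2(ii) upgrade this to the stated convergence. $\square$

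### 3.4 Convergence of the process

We use $\iota$ to turn $U$ into an approximate solution of (1). Assume $(H_\sigma)$ and fix $\eta\in(0,1)$. Let $\Pi$ be the orthogonal projection onto $E_n$, which commutes with $\Theta$.

Because $\mathbb T^d$ is compact, finite dimensional invariant subspaces exhaust $\mathcal K$. So $\Pi$ converges strongly to the identity as $E_0$ and $n$ increase. Define
$$\rho=\Pi B(U,U)-B(\Pi U,\Pi U).$$
By Proposition 1, the bound $|B(U,V)|_{\sigma-1}\le A|U|_\sigma|V|_\sigma$ and dominated convergence, we can choose $E_0$ and $n$ so that
$$\sup_t|(1-\Pi)U|_\sigma^2+\int_0^\infty\Big(|(1-\Pi)U|_{\sigma+1}^2+|(1-\Pi)f|_\sigma^2+|\rho|_{\sigma-1}^2\Big)dt\le\eta^2.\tag{16}$$

Set $\tilde u(t,x)=\iota\,\Theta_x\Pi U(t)$. This is a trigonometric polynomial in $x$. By (7) and (14),
$$\partial_t\tilde u=\nu\Delta\tilde u+B_N(\tilde u,\tilde u)+\iota\Theta_x(\Pi f+\rho).$$

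Consider the event on which the following three properties hold.

- The bound of Lemma 2(i) holds.
- $|\langle\iota a,\iota b\rangle_N-\langle a,b\rangle|\le\eta|a||b|$ for all $a,b\in E_{n+1}$.
- The differences between $(u_0^\alpha,f^\alpha)_\alpha$ and $\iota\Theta_x\Pi(U_0,f)$ have norms at most $2\eta$ in $H^\sigma$ and $L^2(\mathbb R_+;H^\sigma)$ respectively.

Its probability tends to one. For the second property this is Proposition 3. For the third it is the law of large numbers, since the coordinates of the differences are independent copies of $\Theta_x(1-\Pi)(U_0,f)$.

On this event,
$$\sup_x|\tilde u(t,x)|_N\le2|U(t)|,\qquad\|\tilde u(t)\|_\sigma\le2|U(t)|_\sigma.\tag{17}$$
Moreover, for any solution $u$ of (1), the difference $w=u-\tilde u$ satisfies
$$\partial_tw=\nu\Delta w+B_N(u,u)-B_N(\tilde u,\tilde u)+h,\qquad\|w(0)\|_\sigma^2+\int_0^\infty\|h\|_{\sigma-1}^2\le A\eta^2.\tag{18}$$

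*Proof of Theorem 2.* Take $\sigma=0$, and let $u$ be any Leray–Hopf solution. We use the weak–strong uniqueness computation of Serrin [22]. Add the energy inequality for $u$ to the energy identity for $\tilde u$. Then subtract twice the identity for $\langle u,\tilde u\rangle$, which holds because $\tilde u$ is a valid test function.

The nonlinear terms combine into $b(u,u,\tilde u)+b(\tilde u,\tilde u,u)=b(w,w,\tilde u)$. Hence
$$\|w(t)\|_0^2+2\nu\int_0^t\|w\|_1^2\le\|w(0)\|_0^2+2\int_0^t\Big(K\sup_x|\tilde u|_N\,\|w\|_0+\|h\|_{-1}\Big)\|w\|_1.$$
By (17), the square of $\sup_x|\tilde u|_N$ has integral at most $4\int_0^\infty|U|^2<\infty$. Young's inequality and Gronwall's lemma give
$$\sup_{t\ge0}\|w(t)\|_0^2+\int_0^\infty\|w\|_1^2\le A\eta^2.\tag{19}$$

Combine (16), (19), the near isometry of $\iota$ and the Cauchy–Schwarz inequality in $k$. This gives $\sum_k|C_N-C|\le A\eta$, uniformly in $s$ and $t$.

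For the second assertion, write
$$\tilde u^\alpha(t,x)=\sum_lz_l^\alpha\,\langle\Theta_x\Pi U(t),e_l\rangle.$$
By Proposition 3 and the method of moments, the empirical law of the $\tilde u^\alpha$ converges in $\mathcal W_2$, in probability, to the law of $Z(\Theta_x\Pi U)$. This law is within $\eta$ of $Q$ by (16). The empirical laws of the $u^\alpha$ and of the $\tilde u^\alpha$ are within $A\eta$ of each other by (19). Since $\eta$ is arbitrary, the theorem follows. $\square$

*Proof of Theorem 3, parts 1 and 2.* We use the stability of strong solutions, in the spirit of [8]. Let $\sigma>d/2$. Apply the scalar algebra property of $H^\sigma$ to the functions with Fourier coefficients $|\hat u(k)|_N$ and $|\hat v(k)|_N$. With Lemma 2(i), this gives
$$\|B_N(u,v)\|_{\sigma-1}\le A\|u\|_\sigma\|v\|_\sigma.$$
For the local strong solution, (18) then yields
$$\tfrac12\tfrac d{dt}\|w\|_\sigma^2+\nu\|w\|_{\sigma+1}^2\le A_0\big(\|\tilde u\|_\sigma+\|w\|_\sigma\big)\|w\|_\sigma\|w\|_{\sigma+1}+\|h\|_{\sigma-1}\|w\|_{\sigma+1},$$
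with $A_0$ independent of $N$ and $\eta$. As long as $A_0\|w\|_\sigma\le\nu/4$, it follows that
$$\tfrac d{dt}\|w\|_\sigma^2\le A\big(|U|_\sigma^2\|w\|_\sigma^2+\|h\|_{\sigma-1}^2\big).$$
Since $|U|_\sigma^2$ is integrable, $\|w\|_\sigma\le A\eta$ throughout this time interval. For $\eta$ small enough, the threshold $\nu/(4A_0)$ is never reached. So the solution is global and bounded in $H^\sigma$, which proves part 1.

The flows are exchangeable, and $\hat\mu_N\to Q$ in probability. For exchangeable systems, convergence of the empirical measure to a deterministic law is equivalent to propagation of chaos [23, Proposition 2.2]. This proves part 2. $\square$

## 4 Response function and dissipation range

### 4.1 The mean response

So far $R$ has been an auxiliary kernel. We now identify it with the linear response of the finite system.

*Proof of Theorem 3, part 3.* Fix $k\ne0$ and $s$. Let $\xi$ be a homogeneous Gaussian field, independent of the data, with spectrum $P(k)$ at $\pm k$ and zero elsewhere. Give each flow an independent copy $\xi^\alpha$, and add the span $\mathcal K'$ of $\xi$ to $\mathcal K$. This does not change $U$, whose trees have no leaf in $\mathcal K'$.

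Let $V$ solve
$$\dot V=-\nu|\mathbf K|^2V+2B(U,V),\qquad V(s)=\xi.$$
It lies in the closed span of the trees with exactly one leaf in $\mathcal K'$. Hence $V_j\lrcorner U_l=0$, and $V$ is orthogonal to all translates of $U$. Therefore
$$2B(U,V)=\Xi'+\Lambda(U,V),\qquad \Xi'_i=2M_{ijl}(\mathbf K)(V_j\vee U_l).$$
Repeat the proof of Proposition 2 with $\Xi'$ in place of $\Xi$. Only the first of the two contractions in (12) survives, and the factor $2$ in $\Xi'$ compensates for the missing one. We obtain
$$V(t)=R(\mathbf K;t,s)\xi+\int_s^tR(\mathbf K;t,r)\Xi'(r)\,dr.$$
Since $\Xi'\perp\mathcal K'$, the cross-spectrum of $V(t)$ and $\xi$ at $k$ equals $R(k;t,s)P(k)=R(k;t,s)$.

Choose $E_0\supset\mathcal K'$ and $n$ large enough that, in addition to (16), two conditions hold on $[s,t]$. First, $|(1-\Pi)V|\le\eta$. Second, $\rho'=\Pi B(U,V)-B(\Pi U,\Pi V)$ has norm at most $\eta$ in $L^2$ for $|\cdot|_{-1}$.

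Let $v=\mathcal U_N(\cdot,s)(\xi^\alpha)_\alpha$ and $\tilde v=\iota\Theta_x\Pi V$. Their difference $y$ vanishes at time $s$ and satisfies
$$\partial_ty=\nu\Delta y+2B_N(u,y)+2B_N(u-\tilde u,\tilde v)-2\iota\Theta_x\rho'.$$
The fields $u$ and $\tilde v$ are bounded pointwise, by part 1 and by homogeneity respectively. The $L^2$ energy estimate and (19) give $\|y(t)\|_0\le A\eta$. Thus, in probability,
$$X_N:=\frac1N\sum_\alpha\hat v^\alpha(k,t)\hat\xi^\alpha(k)^*\longrightarrow R(k;t,s).$$

The expectation of $X_N$ over the $\xi^\alpha$ is $R_N(k;t,s)$. The events of part 1 and Lemma 2(i) do not involve the $\xi^\alpha$, and on them $|X_N|\le A\|(\xi^\alpha)_\alpha\|_0^2$. This bound is uniformly integrable, so the convergence passes to the conditional expectation. $\square$

### 4.2 The dissipation range

Kraichnan [16] predicted that DIA spectra decay exponentially at large wavenumbers. The representation (7) gives the upper bound, by the method of Foias and Temam [11].

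**Proposition 4.** *Let $\Gamma=\mathbb Z^d$ or $\mathbb R^d$, $f=0$ and $\mathcal E=\int\operatorname{tr}C_0\,dk>0$. There are constants $c,A>0$, depending only on $d$, such that*
$$\int_\Gamma e^{2\ell(t)|k|}\operatorname{tr}C(k;t,t)\,dk\le A\,\mathcal E,\qquad \ell(t)=\min\big(\sqrt{\nu t},\ c\,\nu/\sqrt{\mathcal E}\big).$$

*Proof.* For $y\in\mathbb R^d$, we have $e^{y\cdot\mathbf K}\Phi(a,b)=\Phi(e^{y\cdot\mathbf K}a,e^{y\cdot\mathbf K}b)$ whenever the right side is defined. For vectors with bounded spectrum, this follows by analytic continuation from $\Theta_x$. It extends to the general case because $e^{y\cdot\mathbf K}$ is closed.

For $\epsilon\in\{\pm1\}^d$ and $r\le t$,
$$(\sqrt{\nu t}-\sqrt{\nu r})\,\epsilon\cdot k-\nu(t-r)|k|^2\le\tfrac d2-\tfrac\nu2(t-r)|k|^2.$$
Let $U^{(n)}$ be the Picard iterates of (7), and set $a_n=\sup_{t\le t_*}|e^{\sqrt{\nu t}\,\epsilon\cdot\mathbf K}U^{(n)}(t)|$. Then
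$$a_0\le A\sqrt{\mathcal E},\qquad a_{n+1}\le A\sqrt{\mathcal E}+A\sqrt{t_*/\nu}\;a_n^2.$$
Take $t_*=c^2\nu/\mathcal E$ with $c$ small. The iterates then converge to $U$ on $[0,t_*]$, and $a_n\le2A\sqrt{\mathcal E}$. Fatou's lemma and summation over $\epsilon$ give the claim for $t\le t_*$. For $t>t_*$, restart (7) at time $t-t_*$ and use the fact that $|U|$ decreases. $\square$

## 5 Discussion

For viscous homogeneous flows, the DIA is the exact mean-field limit of the random coupling model. This holds for the covariance, for the law of the flows and for the response. The limit equations are globally well posed in the energy class, and the finite system inherits their regularity with high probability. Both facts come from the same mechanism: averaging over many flows makes the energy density constant in space, which rules out concentration.

The results have some limits. We treated the model with a full tensor of independent couplings, not the original version of [17], which uses fewer random coefficients. Sustained forcing is covered on any finite time interval, by cutting it off, but we do not exchange the limits $t\to\infty$ and $N\to\infty$ for it. We obtain no rate of convergence, and our constants degenerate as $\nu\to0$. In particular, anomalous dissipation and the $k^{-3/2}$ inertial range predicted by the DIA remain open. They can now be posed as questions about the single deterministic equation (7).

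## A Proofs

### A.1 Proof of Lemma 1

The Duhamel form of (4) is $R=R^0+\mathcal N(C,R,R)$, where $R^0=e^{-\nu|k|^2(t-s)}P$ and
$$\mathcal N(C,R,R')(k;t,s)=\int_s^te^{-\nu|k|^2(t-t')}\int_s^{t'}\Sigma[C,R](k;t',r)\,R'(k;r,s)\,dr\,dt'.$$
Fix $T$. For $z\ge0$, let $\|R\|_{T,z}$ be the norm $\|R\|_T$ with the extra weight $e^{-z(t-s)}$. Since $|M(k)|\le A|k|$, we have
$$|\Sigma(k;t',r)|\le A|k|\,\|C\|_T\|R\|_{T,z}\frac{e^{z(t'-r)}}{\sqrt{t'-r}},\qquad|k||R'(k;r,s)|\le\|R'\|_{T,z}\frac{e^{z(r-s)}}{\sqrt{r-s}}.$$
The inner integral in $\mathcal N$ is therefore at most
$$\pi A\,\|C\|_T\|R\|_{T,z}\|R'\|_{T,z}\,e^{z(t'-s)}.\tag{20}$$

**(i)** The outer integral in $\mathcal N$ contributes the factor
$$\frac{1+|k|\sqrt T}{z+\nu|k|^2}\le\frac1z+\frac{\sqrt T}{2\sqrt{\nu z}}.$$
Also, $\|R^0\|_{T,z}$ is bounded independently of $z$. For large $z$, the map $R\mapsto R^0+\mathcal N(C,R,R)$ is thus a contraction on a ball. The same estimate shows that any two solutions of finite norm coincide. The solutions for different $T$ are therefore consistent.

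**(ii)** Suppose that two admissible solutions agree up to a time $t_0<T$. Let $h\le1$ with $t_0+h\le T$. Denote by $\delta_C$ and $\delta_R$ the norms of their differences up to time $t_0+h$. In this part, $A$ depends on the norms of the two solutions on $[0,T]$.

In the difference of the two equations (4), only times $t'>t_0$ contribute. We use (20) with $z=0$, together with
$$(1+|k|\sqrt T)\min\big(h,(\nu|k|^2)^{-1}\big)\le A\sqrt h.$$
This gives $\delta_R\le A\sqrt h\,(\delta_C+\delta_R)$.

For (5), we use the bounds
$$\int|W(k;r,r')|\,dk\le A|f(r)||f(r')|,\qquad\int|k|^{-2}|F(k;r,r')|\,dk\le A\|C\|_T^2,$$
and the corresponding bilinear bound for the difference of the kernels $F$. That difference vanishes unless $\max(r,r')>t_0$. Since $|k||R(k;t,r)|\le A(t-r)^{-1/2}$, we get $\delta_C\le A(\delta_R+\sqrt h\,\delta_C)$.

For $h$ small enough, independently of $t_0$, these two inequalities force $\delta_C=\delta_R=0$. Iterating from $t_0=0$ proves uniqueness. $\square$

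### A.2 Proof of Lemma 2

**(i)** The norm of $\Phi_N$ is $N^{-1/2}$ times the supremum of $\varphi(a,b,c)$ over Euclidean unit vectors. This supremum is at most four times the maximum over a $1/4$-net, which can be chosen with at most $9^N$ points. For fixed unit vectors, $\varphi(a,b,c)$ is sub-Gaussian with variance proxy at most $6\kappa$. The maximum over the net therefore exceeds $\lambda\sqrt N$ with probability at most $9^{3N}e^{-\lambda^2N/(12\kappa)}$. It suffices to take $\lambda$ large.

**(ii)** The count below is of the kind used for tree expansions of iterative algorithms [3, 15]. By (13), $S_N(p)^r$ is a finite linear combination, with coefficients independent of $N$, of expressions
$$N^{-r-v}\sum_{\text{labels}}\ \prod_{m=1}^v\varphi_{\alpha_m\beta_m\gamma_m}\ \prod z_l^\alpha.$$
The last product involves only indices $l\le n_0$. Every label is connected to one of $r$ root labels through the triples $\{\alpha_m,\beta_m,\gamma_m\}$.

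Group the terms according to which labels coincide. There are finitely many such patterns, and the expectation of a term is bounded and depends only on its pattern. The couplings are independent and centered, so this expectation vanishes unless every triple occurs at least twice. The number $g$ of distinct triples is then at most $v/2$.

The distinct labels and triples form a hypergraph with at most $r$ connected components. It thus has at most $2g+r\le v+r$ labels. Equality requires that every triple occur exactly twice and consist of three distinct labels.

Patterns with fewer than $v+r$ labels contribute $O(1/N)$. For the other patterns, the number of labelings is $N^{v+r}(1+o(1))$, and the product of the couplings has expectation $1$. The remaining factor involves only the Gaussian data. The limit therefore exists and is the same for all admitted coupling laws. $\square$
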